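\documentclass[twoside]{amsart}
\usepackage{amssymb}
\usepackage[bookmarksnumbered]{hyperref}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{examples}[theorem]{\sc Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{claim}[theorem]{}

\def\ot{\otimes}
\def\Id{\mathrm{Id}}
\def\HH{\mathrm{HH}}
\def\gr{\mathrm{gr}}
\def\calN{\mathcal{N}}
\def\B{\mathfrak{B}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\CC{\mathbb{C}}

\begin{document}
\pagestyle{headings}
\title[Wedge Filtrations and Cyclotomic Hilbert Series]{Wedge Filtrations and Cyclotomic Hilbert Series of Nichols Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
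In every known example, the Hilbert series of a finite dimensional Nichols algebra over a group is a product of cyclotomic polynomials. Outside diagonal type this has been checked case by case, and Lentner and Lochmann found the same behaviour for graded traces. We prove both statements for every group and every field. They follow from a theorem on finite dimensional connected coideal subalgebras of graded Hopf algebras. The same theorem shows that, if $D$ is any Hopf subalgebra of a finite dimensional Hopf algebra, then the Poincar\'e polynomial of the filtration by the wedge powers of $D$ is $\dim D$ times a product of cyclotomic polynomials. No classification result is used.
\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a group and let $V$ be a Yetter--Drinfeld module over $G$. The Nichols algebra $\B(V)$ was first constructed, inside a cotensor coalgebra, in \cite{Ni}, and it is the basic invariant of a pointed Hopf algebra (see \cite{AS}). Assume that $\B(V)$ is finite dimensional and put $(n)_t=1+t+\dots+t^{n-1}$. When the braiding is diagonal, the basis found in \cite{Kh} shows that the Hilbert series of $\B(V)$ is a product of factors $(n)_{t^r}$. In general no such basis is known, and yet the series keep factoring. For instance, the Fomin--Kirillov algebras \cite{FK} attached to $S_3$, $S_4$ and $S_5$ have Hilbert series
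\[
(2)_t^2(3)_t,\qquad (2)_t^2(3)_t^2(4)_t^2,\qquad (4)_t^4(5)_t^2(6)_t^4 .
\]
In \cite{GHV} and \cite{HLV}, factorizations of this kind serve as hypotheses for classification. In \cite{LL}, Lentner and Lochmann address the problem of explaining why the Hilbert series splits into cyclotomic polynomials. They observe that the graded traces of group elements and of automorphisms split as well; they treat the diagonal case and the algebras obtained by folding, and check other examples by computer. In \cite{BLM}, cyclotomic Hilbert series appear for subalgebras of the Fomin--Kirillov algebras. The classifications in \cite{HV} and \cite{AHV} allow one to inspect further cases, namely non-simple modules and solvable groups under the hypotheses made there. To our knowledge the general problem has remained open.

We solve it in Theorem \ref{teo: Nichols}: \emph{over any field and any group, the Hilbert series of a finite dimensional Nichols algebra is a product of cyclotomic polynomials, and the graded trace of an automorphism of finite order vanishes only at roots of unity.} In positive characteristic the traces are Brauer characters. This is deduced from Theorem \ref{teo: main}, which concerns coideal subalgebras of graded Hopf algebras. That theorem also applies to Nichols algebras over finite dimensional Hopf algebras, semisimple or not, and to all the finite dimensional algebras of \cite{BLM}.

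One step of our proof resembles the method of Ardizzoni \cite{Ar}. There an arbitrary subcoalgebra $D$ is made to play the part of the coradical for the union $\widetilde D$ of its wedge powers, and $\widetilde D$ is compared with a cotensor coalgebra over $D$ by projecting the comultiplication onto the lowest layers. We consider the Hopf bimodules over a coideal subalgebra $R$ of $\widetilde D$. Comparison with a cotensor product over $D$ shows that they are free on one side, and their lowest layers show that only finitely many of them are simple. Hence finitely many bimodules filter all the syzygies of $R$. It follows that the Hochschild homology of $R$, twisted by a scalar $z$, vanishes in \emph{all} positive degrees for $z$ outside \emph{one} finite set. On the other hand, a factor $1-t^d$ in the product expansion of the Hilbert series forces homology to exist when $z$ is a $d$-th root of unity. The theorem results from the comparison of these two facts.

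The link between Hilbert series and cyclic words that we use is a twisted form of the one found by Igusa \cite{Ig} for cyclic homology in characteristic zero. Determinants take the place of Euler characteristics, so that the characteristic can be arbitrary. These computations occupy the two appendices.
\medskip

\textbf{Notations.} \ Throughout, $K$ is a field and $p$ is its characteristic exponent, so that $p=1$ in characteristic zero. Graded algebras are $\N$-graded, graded modules are $\Z$-graded, and all structure maps preserve degrees. The degree of a homogeneous element $r$ is $|r|$. A graded algebra $R$ is \emph{connected} if $R_0=K$, and we set $R^+=\bigoplus_{n>0}R_n$. We write $\Delta(h)=h_{(1)}\ot h_{(2)}$ for a comultiplication and $\delta(x)=x_{(-1)}\ot x_{(0)}$ for a left coaction.

Let $R$ be a finite dimensional graded algebra. Its Hilbert series is $h_R(t)=\sum_n(\dim R_n)t^n$. A graded automorphism $\sigma$ of $R$ will be called \emph{regular} if $\sigma^e=\Id$ for some $e\geq1$ prime to $p$. In this case we fix an injective homomorphism $\lambda\mapsto\widehat\lambda$ from the group $\mu_e$ of $e$-th roots of unity of $\overline K$ to $\CC^\times$, and we define the \emph{graded trace}
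\[
h_{R,\sigma}(t)=\sum_n\sum_{\lambda}\widehat\lambda\, t^n\in\CC[t],
\]
where $\lambda$ runs through the eigenvalues of $\sigma$ on $R_n$, with multiplicities. Thus $h_{R,\Id}=h_R$. For $K=\CC$ and $\widehat\lambda=\lambda$ this is $\sum_n\mathrm{tr}(\sigma|R_n)t^n$.

\section{Twisted Hochschild homology}

In this section $R$ is a finite dimensional connected graded algebra.

\begin{claim}\label{cl: HH}
The Hochschild homology $\HH_\bullet(R,N)$ of an $R$-bimodule $N$ is computed by the normalized complex $C_s(N)=N\ot(R^+)^{\ot s}$, $s\geq0$, whose differential is
\begin{equation}\label{eq: b}
\begin{split}
b(x\ot r_1\ot\cdots\ot r_s)={}&xr_1\ot r_2\ot\cdots\ot r_s\\
&+\sum_{i=1}^{s-1}(-1)^i x\ot r_1\ot\cdots\ot r_ir_{i+1}\ot\cdots\ot r_s\\
&+(-1)^s r_sx\ot r_1\ot\cdots\ot r_{s-1}.
\end{split}
\end{equation}
A short exact sequence of bimodules induces a long exact sequence in homology, and $\HH_i(R,N)=0$ for $i\geq1$ when $N$ is a free bimodule. See \cite[Section 1.1]{Lo}.
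\end{claim}

\begin{claim}\label{cl: twist}
If $\alpha$ is an algebra endomorphism of $R$, then $N_\alpha$ (resp. ${}_\alpha N$) denotes the bimodule obtained from $N$ by composing the right (resp. left) action with $\alpha$. If $\alpha$ is bijective, the map $\alpha^{-1}$ is an isomorphism of bimodules
\begin{equation}\label{eq: sides}
R_\alpha\simeq{}_{\alpha^{-1}}R .
\end{equation}
For $z\in K$, let $\theta_z$ be the algebra endomorphism of $R$ given by $\theta_z(r)=z^{|r|}r$. It is bijective if $z\neq0$, while $\theta_0$ is the projection onto $R_0$. We write $N(z)$ for $N_{\theta_z}$. The functor $N\mapsto N(z)$ is exact.
\end{claim}

\begin{lemma}\label{lem: generic}
Let $N$ be a finite dimensional $R$-bimodule which is free as a left $R$-module. Then $\HH_1(R,N(z))=0$ for all but finitely many $z\in K$.
\end{lemma}

\begin{proof}
The spaces $C_s=C_s(N(z))$ are finite dimensional and do not depend on $z$. The differentials $b_s(z):C_s\to C_{s-1}$ are matrices of polynomials in $z$. Since $b_1(z)b_2(z)=0$, the first homology vanishes if and only if
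\[
\mathrm{rank}\,b_1(z)+\mathrm{rank}\,b_2(z)\geq\dim C_1 .
\]
For $z=0$ the first summand in (\ref{eq: b}) is zero. What remains is the bar complex computing $\mathrm{Tor}^R_\bullet(K,N)$, and $\mathrm{Tor}_1^R(K,N)=0$ because $N$ is free. So the inequality holds at $z=0$. A minor which is nonzero at $z=0$ has finitely many zeros, whence the assertion.
\end{proof}

\section{Wedge filtrations and Hopf bimodules}

\begin{claim}\label{cl: wedge}
Let $D$ be a subcoalgebra of a coalgebra $E$ and let $q:E\to E/D$ be the projection. As in \cite{Ar}, the wedge powers of $D$ and their union are
\[
D^0=0,\qquad D^n=\ker\left(q^{\ot n}\Delta^{n-1}\right)\quad(n\geq1),\qquad \widetilde D=\bigcup_nD^n ,
\]
where $\Delta^{n-1}:E\to E^{\ot n}$ is the iterated comultiplication. They form an ascending chain with $D^1=D$, and
\begin{equation}\label{eq: filtration}
\Delta(D^{n+1})\subseteq\sum_{i+j=n}D^{i+1}\ot D^{j+1}
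\end{equation}
(see \cite[Chapter IX]{Sw}). For a subspace $A$ of $E$ we put
\[
\gr_DA=\bigoplus_{n\geq0}\frac{A\cap D^{n+1}}{A\cap D^n}.
\]
This is a graded subspace of $\gr_DE=\gr_D\widetilde D$.
\end{claim}

The next statement is standard; compare \cite{AC}. Recall that a subspace $A$ of $E$ is a left coideal if $\Delta(A)\subseteq E\ot A$.

\begin{proposition}\label{pro: gr}
Let $D$ be a Hopf subalgebra of a Hopf algebra $E$. Then $\gr_DE$ is a graded Hopf algebra whose component of degree zero is $D$. If $A$ is a left coideal subalgebra of $E$, then $\gr_DA$ is a left coideal subalgebra of $\gr_DE$.
\end{proposition}

\begin{proof}
Let $x\in D^{i+1}$ and $y\in D^{j+1}$. By (\ref{eq: filtration}), every iterated coproduct of $x$ is a sum of tensors with at most $i$ factors outside $D$, and similarly for $y$. As $D$ is a subalgebra, $\Delta^{i+j}(xy)$ is a sum of tensors of length $i+j+1$ with at least one factor in $D$. So $xy\in D^{i+j+1}$. The antipode is an anti-coalgebra map preserving $D$, hence it preserves every $D^n$. This proves the first assertion.

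Choose a basis of $E$ which contains a basis of each $D^n$. Expanding the first tensor factor in this basis, we get
\[
(E\ot A)\cap\sum_{i+j=n}D^{i+1}\ot D^{j+1}=\sum_{i+j=n}D^{i+1}\ot(A\cap D^{j+1}).
\]
The left hand side contains $\Delta(A\cap D^{n+1})$, so the subalgebra $\gr_DA$ is a left coideal.
\end{proof}

\begin{claim}\label{cl: graded}
Let $H$ be a graded Hopf algebra and set $D=H_0$. Then $H_n\subseteq D^{n+1}$, so that $H=\widetilde D$. Let $\pi:H\to D$ be the projection. The space
\[
H^{\mathrm{co}\,\pi}=\{h\in H\mid h_{(1)}\ot\pi(h_{(2)})=h\ot1\}
\]
is a connected graded left coideal subalgebra of $H$, and the multiplication $H^{\mathrm{co}\,\pi}\ot D\to H$ is bijective.

Conversely, let $R$ be a connected graded Hopf algebra in the category ${}^D_D\mathcal{YD}$ of Yetter--Drinfeld modules over a Hopf algebra $D$ with bijective antipode. Then the bosonization $H=R\#D$ is a graded Hopf algebra with $H_0=D$ and $H^{\mathrm{co}\,\pi}=R$. The action of a group-like element $g\in D$ on $R$ is the conjugation $r\mapsto grg^{-1}$ in $H$. For these facts see \cite{Ra} and \cite{AS}.
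\end{claim}

For the rest of this section, $H$ is a graded Hopf algebra of arbitrary dimension, $D=H_0$, and $R$ is a finite dimensional connected graded left coideal subalgebra of $H$. Since $\Delta(R)\subseteq(H\ot1)\oplus(H\ot R^+)$ and the counit vanishes on $R^+$, we have
\begin{equation}\label{eq: leading}
\Delta(r)-r\ot1\in H\ot R^+\qquad\text{for every }r\in R.
\end{equation}

\begin{definition}\label{def: Hopf}
A \emph{Hopf module} is a finite dimensional graded left $R$-module $N$ with a graded left $H$-coaction $\delta$ such that
\[
\delta(rx)=r_{(1)}x_{(-1)}\ot r_{(2)}x_{(0)}\qquad(r\in R,\ x\in N).
\]
A \emph{Hopf bimodule} is a Hopf module which is a graded $R$-bimodule and also satisfies $\delta(xr)=x_{(-1)}r_{(1)}\ot x_{(0)}r_{(2)}$. Hopf bimodules, with the maps preserving all these structures, form an abelian category $\calN$ whose objects have finite length. Shifts of the grading are autoequivalences of $\calN$.
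\end{definition}

\begin{claim}\label{cl: free bimodule}
Let $X$ be a finite dimensional graded left $H$-comodule. The free bimodule $R\ot X\ot R$, with the tensor product grading and coaction, belongs to $\calN$. If $X$ is a graded subcomodule of some $N\in\calN$, then the action map $R\ot X\ot R\to N$ is a morphism in $\calN$.
\end{claim}

The following two lemmas rest on the same observation. If $N_d$ is the lowest nonzero component of a graded comodule $N$, then
\begin{equation}\label{eq: bottom}
\delta(N_d)\subseteq D\ot N_d .
\end{equation}
The first is a graded instance of the known freeness theorems for Hopf modules (see e.g. \cite{Ma}). The second parallels the finiteness of dual categories in \cite{EO}.

\begin{lemma}\label{lem: free}
Every Hopf module $N$ is free as a left $R$-module.
\end{lemma}

\begin{proof}
We use induction on $\dim N$ and assume $N\neq0$. Let $X$ be the lowest nonzero component of $N$ and let $q_X:N\to X$ be the projection. Consider the comparison map
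\[
f=(H\ot q_X)\circ\delta:N\longrightarrow H\square_DX\subseteq H\ot X .
\]
By (\ref{eq: leading}) and (\ref{eq: bottom}), for $r\in R$ and $x\in X$ we have $f(rx)=rx_{(-1)}\ot x_{(0)}$. Now the endomorphism $h\ot x\mapsto hx_{(-1)}\ot x_{(0)}$ of $H\ot X$ is bijective, with inverse $h\ot x\mapsto hS(x_{(-1)})\ot x_{(0)}$. Therefore the action map $R\ot X\to N$ is injective, and its image $RX$ is a nonzero free module. Moreover $RX$ is a graded subcomodule of $N$. So $N/RX$ is a Hopf module of smaller dimension, which is free by induction. Hence $N$ is free.
\end{proof}

\begin{lemma}\label{lem: finite}
Assume that the coradical of $H$ is finite dimensional. Then $\calN$ has finitely many simple objects, up to isomorphism and shift.
\end{lemma}

\begin{proof}
Let $N$ be simple. After a shift, its lowest nonzero component is $N_0$. By (\ref{eq: bottom}) this is a subcomodule, so it contains a simple $H$-comodule $X$, concentrated in degree zero. The morphism $R\ot X\ot R\to N$ of \ref{cl: free bimodule} is nonzero, hence surjective. By hypothesis there are finitely many possibilities for $X$, and each object $R\ot X\ot R$ has finitely many composition factors.
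\end{proof}

\section{Main results}

We first show that the exceptional set in Lemma \ref{lem: generic} can be chosen independently of the homological degree.

\begin{theorem}\label{teo: vanishing}
Let $H$ be a graded Hopf algebra with finite dimensional coradical and let $R$ be a finite dimensional connected graded left coideal subalgebra of $H$. Then there is a finite subset $Z$ of $K$ such that
\[
\HH_i(R,N(z))=0\qquad\text{for all }i\geq1,\ N\in\calN,\ z\in K\setminus Z .
\]
\end{theorem}

\begin{proof}
A shift does not change the underlying bimodule. So, by Lemmas \ref{lem: finite}, \ref{lem: free} and \ref{lem: generic}, there is a finite set $Z$, which we take to contain $0$, such that $\HH_1(R,N(z))=0$ for every simple $N\in\calN$ and every $z\notin Z$. Fix $z\notin Z$. By the long exact sequence and induction on the length, $\HH_1(R,N(z))=0$ for every $N\in\calN$.

Given $N\in\calN$, \ref{cl: free bimodule} provides an exact sequence in $\calN$
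\[
0\longrightarrow N'\longrightarrow R\ot N\ot R\longrightarrow N\longrightarrow0 .
\]
As $\theta_z$ is bijective, $(R\ot N\ot R)(z)$ is a free bimodule. Thus
\[
\HH_{i+1}(R,N(z))\simeq\HH_i(R,N'(z))\qquad\text{for }i\geq1 .
\]
Since $N'$ is again in $\calN$, the theorem follows by induction on $i$.
\end{proof}

No coalgebra structure occurs in the next theorem. Its proof relies on the formulas of Appendix \ref{app: words}.

\begin{theorem}\label{teo: criterion}
Let $K$ be algebraically closed, let $R$ be a finite dimensional connected graded algebra and let $\sigma$ be a regular automorphism of $R$. Assume that there is a finite subset $Z$ of $K$ such that
\[
\HH_i(R,{}_{\sigma\theta_\zeta}R)=0\qquad\text{for all }i\geq1,\ \zeta\in K\setminus Z .
\]
Then every zero of $h_{R,\sigma}$ is a root of unity.
\end{theorem}

\begin{proof}
Let $\sigma^e=\Id$ with $e$ prime to $p$. Lemma \ref{lem: words} gives integers $c(d,\lambda)$, for $d\geq1$ and $\lambda\in\mu_e$, such that
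\begin{equation}\label{eq: product}
h_{R,\sigma}(t)=\prod_{d\geq1}\prod_{\lambda\in\mu_e}(1-\widehat\lambda t^d)^{c(d,\lambda)}\qquad\text{in }\CC[[t]] .
\end{equation}
Put $f_d(z)=\prod_\lambda(1-\lambda z^d)^{c(d,\lambda)}\in K(z)$. By Proposition \ref{pro: order} and Lemma \ref{lem: words}, for every $m\geq1$ the function $\prod_{d\mid m}f_d$ has no zero and no pole in $K\setminus Z$. By induction on $m$, the same holds for each $f_m$.

Suppose that $c(d,\lambda)\neq0$. The polynomials $1-\lambda'z^d$, $\lambda'\in\mu_e$, are pairwise coprime. So every solution of $\lambda\zeta^d=1$ is a zero or a pole of $f_d$, and lies in $Z$. The number of these solutions is the largest divisor of $d$ prime to $p$, which is therefore at most $|Z|$. Setting $M=e\cdot p\cdot|Z|!$, we obtain:
\begin{equation}\label{eq: primes}
\text{if }c(d,\lambda)\neq0,\text{ then every prime divisor of }d\text{ divides }M .
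\end{equation}

Write $h_{R,\sigma}(t)=\prod_i(1-a_it)$ with $a_i\in\CC^\times$, and let $s_m=\sum_ia_i^m$. The logarithmic derivative of (\ref{eq: product}) gives
\[
s_m=\sum_{d\mid m}\sum_{\lambda\in\mu_e}d\,c(d,\lambda)\,\widehat\lambda^{\,m/d}\qquad(m\geq1).
\]
Let $u\geq1$ and let $n=1+kM$ with $k\geq0$. By (\ref{eq: primes}), a divisor $d$ of $un$ with $c(d,\lambda)\neq0$ is prime to $n$, hence divides $u$. Moreover $\widehat\lambda^{\,n}=\widehat\lambda$. It follows that
\begin{equation}\label{eq: periodic}
s_{u(1+kM)}=s_u\qquad\text{for all }k\geq0 .
\end{equation}
Choose $u$ so that $(a_i/a_j)^u=1$ whenever $a_i/a_j$ is a root of unity. Let $\beta_1,\dots,\beta_r$ be the distinct numbers among the $a_i^u$, and let $m_1,\dots,m_r\geq1$ be their multiplicities. By the choice of $u$, the numbers $\beta_j^M$ are pairwise distinct. Equation (\ref{eq: periodic}) reads
\[
\sum_{j=1}^rm_j\beta_j\,(\beta_j^M)^k=s_u\cdot1^k\qquad\text{for all }k\geq0 .
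\]
Geometric sequences with distinct ratios are linearly independent, and $m_j\beta_j\neq0$. Hence $\beta_j^M=1$ for every $j$, that is, $a_i^{uM}=1$ for every $i$.
\end{proof}

\begin{theorem}\label{teo: main}
Let $H$ be a graded Hopf algebra over any field $K$ and let $R$ be a graded left coideal subalgebra of $H$. Assume that
\begin{enumerate}
\item[1)] the coradical of $H$ is finite dimensional (e.g. $\dim H_0<\infty$);
\item[2)] $R$ is connected and finite dimensional.
\end{enumerate}
Then the following assertions hold.
\begin{enumerate}
\item[(i)] $h_R$ is a product of cyclotomic polynomials.
\item[(ii)] Let $g\in H$ be a group-like element such that $\sigma:r\mapsto grg^{-1}$ is a regular automorphism of $R$. Then every zero of $h_{R,\sigma}$ is a root of unity.
\end{enumerate}
\end{theorem}

\begin{proof}
Every simple comodule over $H\ot\overline K$ is a composition factor of $X\ot\overline K$ for some simple $H$-comodule $X$. So the hypotheses survive extension of scalars, and we may assume that $K$ is algebraically closed.

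(ii) The group-like elements of $H$ have degree zero. Hence $N=Rg^{-1}=g^{-1}R$ is a graded $R$-subbimodule and a left coideal of $H$, so it is an object of $\calN$. For $x,r\in R$ we have $xg^{-1}r=x\sigma^{-1}(r)g^{-1}$. Therefore, for $z\neq0$, (\ref{eq: sides}) yields
\[
N(z)\simeq R_{\sigma^{-1}\theta_z}\simeq{}_{\sigma\theta_{1/z}}R .
\]
By Theorem \ref{teo: vanishing}, the hypothesis of Theorem \ref{teo: criterion} is satisfied, and (ii) follows.

(i) Take $g=1$. Then $h_R$ has rational coefficients and all its zeros are roots of unity, so it is a constant multiple of a product of cyclotomic polynomials. Since $h_R(1)\neq0$, the factor $t-1$ does not occur. Since $h_R(0)=1$, the constant is $1$.
\end{proof}

\begin{theorem}\label{teo: wedge}
Let $D$ be a Hopf subalgebra of a Hopf algebra $E$.
\begin{enumerate}
\item[(i)] If $\widetilde D$ is finite dimensional (e.g. if $E$ is), then
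\[
\frac1{\dim D}\sum_{n\geq0}\dim\left(D^{n+1}/D^n\right)t^n
\]
is a product of cyclotomic polynomials.
\item[(ii)] If the coradical of $D$ is finite dimensional and $A$ is a finite dimensional left coideal subalgebra of $E$ with $A\cap D=K$, then the Hilbert series of $\gr_DA$ is a product of cyclotomic polynomials.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H=\gr_DE$, as in Proposition \ref{pro: gr}. The coradical of a graded coalgebra lies in degree zero, so the coradical of $H$ is that of $D$. For (i), apply Theorem \ref{teo: main} to $R=H^{\mathrm{co}\,\pi}$ and note that $h_H=(\dim D)h_R$ by \ref{cl: graded}. For (ii), apply it to $R=\gr_DA$.
\end{proof}

We come to the problem stated in the Introduction. By a \emph{braided automorphism} of a graded Hopf algebra $R$ in ${}^D_D\mathcal{YD}$ we mean a graded algebra and coalgebra automorphism $\sigma$ such that $\sigma\ot\sigma$ commutes with the braiding of $R\ot R$. When $D=KG$, every element of $G$ acts as a braided automorphism. Every automorphism of the braided vector space $V$ extends to a braided automorphism of $\B(V)$.

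\begin{theorem}\label{teo: Nichols}
Let $K$ be any field and let $D$ be either a finite dimensional Hopf algebra or the group algebra of an arbitrary group. Let $R$ be a finite dimensional connected graded Hopf algebra in ${}^D_D\mathcal{YD}$, for instance a finite dimensional Nichols algebra. Then the following assertions hold.
\begin{enumerate}
\item[(i)] $h_R$ is a product of cyclotomic polynomials.
\item[(ii)] If a group-like element of $D$ acts on $R$ by a regular automorphism $\sigma$, then every zero of $h_{R,\sigma}$ is a root of unity.
\item[(iii)] If $D$ is a group algebra, the same is true for every regular braided automorphism $\sigma$ of $R$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $D$ is finite dimensional, (i) and (ii) follow from Theorem \ref{teo: main} applied to $H=R\#D$. Let $D=KG$. It is enough to prove (iii), since it contains (ii), and (i) follows from the case $\sigma=\Id$ as in Theorem \ref{teo: main}. We may assume that $K$ is algebraically closed. Let $\sigma^e=\Id$ with $e$ prime to $p$.

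We first change the group. Let $\Gamma'$ be the group of all braided automorphisms of $R$. Pushing the $G$-grading forward along $G\to\Gamma'$, we get a decomposition $R=\bigoplus_{\gamma\in\Gamma'}R^\gamma$. In terms of the braiding $c$,
\[
R^\gamma=\{x\in R\mid c(x\ot y)=\gamma(y)\ot x\text{ for all }y\in R\}.
\]
Indeed, if $x=\sum_\eta x_\eta$ with $x_\eta\in R^\eta$, then $c(x\ot y)=\sum_\eta\eta(y)\ot x_\eta$, and the nonzero $x_\eta$ are linearly independent. This description gives $\eta(R^\gamma)=R^{\eta\gamma\eta^{-1}}$ for all $\eta\in\Gamma'$. Let $\Gamma\subseteq\Gamma'$ be generated by $\sigma$ and by the finitely many $\gamma$ with $R^\gamma\neq0$. Then $R$ is a graded Hopf algebra in ${}^{K\Gamma}_{K\Gamma}\mathcal{YD}$, with the same braiding.

Next we change the field. Choose a basis of $R$ which contains $1$ and is homogeneous for both gradings. Let $\Lambda$ be the subring of $K$ generated by $1/e$, by $\mu_e$, by the structure constants of the braided Hopf algebra $R$, and by the matrix entries of the above generators of $\Gamma$ and of their inverses. This ring is finitely generated, so its quotient $F$ by a maximal ideal is a finite field. The $\Lambda$-span of the basis is stable under $\Gamma$ and under all the structure maps. Its reduction $\overline R$ is thus a connected graded Hopf algebra in the category of Yetter--Drinfeld modules over $F\overline\Gamma$, where the finite group $\overline\Gamma$ is the image of $\Gamma$ in $\mathrm{GL}(\overline R)$.

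Since $e$ is invertible in $F$, the image $\overline\sigma$ of $\sigma$ is regular, and reduction identifies $\mu_e$ with the group of $e$-th roots of unity of $\overline F$. The characteristic polynomial of $\sigma$ on $R_n$ reduces to that of $\overline\sigma$ on $\overline R_n$. Under this identification we therefore have $h_{R,\sigma}=h_{\overline R,\overline\sigma}$. We conclude by (ii) for the finite dimensional Hopf algebra $F\overline\Gamma$.
\end{proof}

\begin{corollary}\label{coro: bounds}
Let $R$ be as in Theorem \ref{teo: main} or Theorem \ref{teo: Nichols}, and let $T$ be its top degree. Then $\dim R_n\leq\binom Tn$ for every $n$. Moreover, if $D$ is a Hopf subalgebra of a finite dimensional Hopf algebra $E$ and $D^{T+1}=E$, then $\dim E\leq2^T\dim D$.
\end{corollary}

\begin{proof}
We have $h_R(t)=\prod_{i=1}^T(1-a_it)$ with $|a_i|=1$, which gives the first bound. The polynomial of Theorem \ref{teo: wedge}(i) is a product of at most $T$ such factors, and its value at $t=1$ is $\dim E/\dim D$.
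\end{proof}

For $p\neq2$, both bounds are attained by an exterior algebra and its bosonization with the group of order two.

\begin{corollary}\label{coro: Euler}
Let $R$ be as in Theorem \ref{teo: main} or Theorem \ref{teo: Nichols}. Then the Euler characteristic $\sum_i(-1)^i\dim\mathrm{Tor}^R_i(K,K)_m$ is a quasi-polynomial function of the internal degree $m\geq1$. If $R$ is Koszul, its Betti numbers grow at most polynomially.
\end{corollary}

\begin{proof}
The bar complex shows that these Euler characteristics are the coefficients of $1/h_R(t)$, a rational function whose poles are roots of unity. If $R$ is Koszul, only $i=m$ contributes.
\end{proof}

\begin{examples}\label{ex}
We list some situations covered by Theorem \ref{teo: main}, and one which is not.\smallskip

$\bullet$ \emph{Subalgebras of the Fomin--Kirillov algebras.} The algebra $\mathcal E_n$ of \cite{FK}, with generators $x_{ij}$, is a connected graded Hopf algebra in the category of Yetter--Drinfeld modules over $S_n$ (see \cite{MS}). In its bosonization,
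\[
\Delta(x_{ij})=x_{ij}\ot1+(i\,j)\ot x_{ij}.
\]
So, for any graph $Q$ on $n$ vertices, the subalgebra $\mathcal E_Q$ generated by the edges of $Q$ is a left coideal. When $\mathcal E_Q$ is finite dimensional, its Hilbert series is known to be symmetric \cite{BLM}. By Theorem \ref{teo: main} it is a product of cyclotomic polynomials, whether or not $\mathcal E_n$ is finite dimensional.\smallskip

$\bullet$ \emph{Finite Coxeter groups.} The nil-Coxeter algebra of a finite Coxeter group $W$ is the subalgebra generated by the simple roots in a Nichols algebra over $W$ (see \cite{Ba}). It is a left coideal for the same reason. We recover the classical fact that the Poincar\'e polynomial of $W$ is a product of cyclotomic polynomials \cite{So}.\smallskip

$\bullet$ \emph{Powers of a Hopf ideal.} Let $I$ be a Hopf ideal of a finite dimensional Hopf algebra $L$. The wedge powers of $D=(L/I)^*$ in $L^*$ are the annihilators of the powers of $I$. By Theorem \ref{teo: wedge}, all zeros of $\sum_n\dim(I^n/I^{n+1})t^n$ are roots of unity. For the augmentation ideal of a $p$-group this follows from Jennings' formula \cite{Je}.\smallskip

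$\bullet$ \emph{Hypothesis 1) cannot be omitted.} For every $n\geq3$, Gurevich \cite{Gu} constructs rigid braidings of Hecke type whose Nichols algebra has Hilbert series $1+nt+t^2$. A rigid braiding is realized by a Yetter--Drinfeld module over some Hopf algebra \cite{Ta}, and the zeros of this polynomial are not roots of unity.
\end{examples}

\begin{remark}
We do not prove that the cyclotomic factors of $h_R$ can always be grouped into polynomials $(n)_{t^r}$. Nor do we prove polynomial growth of the Betti numbers outside the Koszul case. For Nichols algebras over finite dimensional Hopf algebras, such growth is predicted by the finite generation conjecture of Etingof and Ostrik \cite{EO}. Corollary \ref{coro: Euler} confirms this prediction for Euler characteristics.
\end{remark}

\appendix

\section{Determinants of chain maps}

The following elementary fact replaces the additivity of Euler characteristics.

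\begin{lemma}\label{lem: det}
Let $O$ be a discrete valuation ring with valuation $v$ and residue field $F$. Let $P$ and $Q$ be bounded complexes of finitely generated free $O$-modules, with the same terms and possibly different differentials. Let $f:P\to Q$ be a chain map with $\det f_s\neq0$ for all $s$, and let $C$ be its mapping cone. If $C\ot_OF$ is exact, then
\[
\sum_s(-1)^s\,v(\det f_s)=0 .
\]
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer. The long exact sequence of
\[
0\longrightarrow C\overset{\varpi}{\longrightarrow}C\longrightarrow C\ot_OF\longrightarrow0
\]
shows that $\varpi$ acts surjectively on the homology of $C$. By Nakayama's Lemma, $C$ is exact. So $f$ is an injective quasi-isomorphism, and $\mathrm{Coker}(f)$ is a bounded exact complex. By the theory of elementary divisors, its $s$-th term has length $v(\det f_s)$. The alternating sum of these lengths is zero.
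\end{proof}

\section{Cyclic words and the formulas used in Theorem \ref{teo: criterion}}\label{app: words}

Here $K$ is algebraically closed, $R$ is a finite dimensional connected graded algebra, and $\sigma$ is a graded automorphism of $R$ with $\sigma^e=\Id$, where $e$ is prime to $p$. The letter $z$ denotes an indeterminate.

\begin{claim}
For $s\geq1$ let $T_s=(R^+)^{\ot s}\ot K[z]$, and let $T_{s,m}$ be its component of degree $m$ for the grading induced by $R$. This is a free $K[z]$-module of finite rank, and it is zero for $s>m$. Put $\alpha=\sigma\theta_z$, an endomorphism of the $K[z]$-algebra $R[z]$. Define $K[z]$-linear maps $\tau:T_s\to T_s$ and $b':T_s\to T_{s-1}$ by
\begin{align*}
\tau(r_1\ot\cdots\ot r_s)&=(-1)^{s-1}\alpha(r_s)\ot r_1\ot\cdots\ot r_{s-1},\\
b'(r_1\ot\cdots\ot r_s)&=\sum_{i=1}^{s-1}(-1)^{i-1}r_1\ot\cdots\ot r_ir_{i+1}\ot\cdots\ot r_s ,
\end{align*}
with $b'=0$ on $T_1$. Since $\tau$ vanishes at $z=0$, the determinant of $1-\tau$ on $T_{s,m}$ is a polynomial with constant term $1$. For $m\geq1$ we may thus set
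\[
F_m(z)=\prod_{s=1}^m\det\left(1-\tau\mid T_{s,m}\right)^{(-1)^s}\in K(z)^\times .
\]
\end{claim}

\begin{proposition}\label{pro: order}
Let $\zeta\in K$ and assume that $\HH_i(R,{}_{\sigma\theta_\zeta}R)=0$ for all $i\geq1$. Then, for every $m\geq1$, $\zeta$ is neither a zero nor a pole of $F_m$.
\end{proposition}

\begin{proof}
Let $C$ be the component of degree $m$ of the complex (\ref{eq: b}) of the bimodule ${}_\alpha R[z]$, formed over $K[z]$. As $R=K\oplus R^+$ and $m\geq1$, we have
\[
C_0=T_{1,m},\qquad C_s=T_{s+1,m}\oplus(1\ot T_{s,m})\quad(s\geq1).
\]
The summands $T_{s+1,m}$ form a subcomplex $(T_{\bullet+1,m},b)$. For $w\in T_{s,m}$, formula (\ref{eq: b}) gives
\[
b(1\ot w)=(1-\tau)w-1\ot b'w .
\]
From $b^2=0$ we get $b'^2=0$ and $b(1-\tau)=(1-\tau)b'$. So $C$ is the mapping cone of the chain map
\[
1-\tau:(T_{\bullet+1,m},b')\longrightarrow(T_{\bullet+1,m},b).
\]
The specialization of $C$ at $z=\zeta$ has no homology in positive homological degrees, by hypothesis. Its Euler characteristic is zero, because each $T_{s,m}$ occurs once in $C_{s-1}$ and once in $C_s$. Hence this specialization is exact. Now apply Lemma \ref{lem: det} over the local ring $K[z]_{(z-\zeta)}$.
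\end{proof}

\begin{lemma}\label{lem: words}
There are integers $c(d,\lambda)$, for $d\geq1$ and $\lambda\in\mu_e$, such that
\begin{align}
F_m(z)&=\prod_{d\mid m}\prod_{\lambda\in\mu_e}(1-\lambda z^d)^{c(d,\lambda)}&&\text{in }K(z),\text{ for every }m\geq1,\label{eq: Fm}\\
h_{R,\sigma}(t)&=\prod_{d\geq1}\prod_{\lambda\in\mu_e}(1-\widehat\lambda t^d)^{c(d,\lambda)}&&\text{in }\CC[[t]].\label{eq: h}
\end{align}
\end{lemma}

\begin{proof}
Since $e$ is prime to $p$, the space $R^+$ has a homogeneous basis $\mathcal B$ of eigenvectors of $\sigma$. We regard $\mathcal B$ as an alphabet. For a nonempty word $w$, let $\ell(w)$ be its length, let $|w|$ be the sum of the degrees of its letters, and let $\lambda_w\in\mu_e$ be the product of their eigenvalues. A word is \emph{primitive} if it is not a proper power. Let $\mathcal L$ be a set of representatives of the primitive words up to rotation, for instance the Lyndon words. We define
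\begin{equation}\label{eq: c}
c(d,\lambda)=\sum_{\substack{u\in\mathcal L\\|u|=d,\ \lambda_u=\lambda}}(-1)^{\ell(u)}
+\#\left\{u\in\mathcal L\mid\ell(u)\text{ odd},\ 2|u|=d,\ \lambda_u^2=\lambda\right\}.
\end{equation}

Let us prove (\ref{eq: Fm}). The words of length $s$ and degree $m$ form a basis of $T_{s,m}$, which $\tau$ rotates up to scalars. Each orbit contains exactly one word $u^j$ with $u\in\mathcal L$; here $j|u|=m$ and $s=j\ell$, where $\ell=\ell(u)$. This orbit has $\ell$ elements. Putting $y_u=\lambda_uz^{|u|}$, we have
\[
\tau^\ell(u^j)=(-1)^{(j\ell-1)\ell}y_u\,u^j=(-1)^{(j-1)\ell}y_u\,u^j .
\]
So the determinant of $1-\tau$ on the span of the orbit is $1-(-1)^{(j-1)\ell}y_u$, and it enters $F_m$ with exponent $(-1)^{j\ell}$. If $\ell$ is even or $j$ is odd, this contribution is $(1-y_u)^{(-1)^\ell}$. If $\ell$ is odd and $j$ is even, it is
\[
1+y_u=(1-y_u)^{-1}(1-y_u^2).
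\]
Therefore
\[
F_m(z)=\prod_{\substack{u\in\mathcal L\\|u|\text{ divides }m}}(1-y_u)^{(-1)^{\ell(u)}}
\prod_{\substack{u\in\mathcal L,\ \ell(u)\text{ odd}\\2|u|\text{ divides }m}}(1-y_u^2),
\]
which is (\ref{eq: Fm}) in view of (\ref{eq: c}).

We turn to (\ref{eq: h}). Every word is uniquely a nonincreasing product of Lyndon words \cite[Chapter 5]{Lot}. For commuting variables $x_a$, $a\in\mathcal B$, this gives the identity
\[
1-\sum_{a\in\mathcal B}x_a=\prod_{u\in\mathcal L}(1-x_u),
\]
where $x_u$ is the product of the variables attached to the letters of $u$. Substitute $x_a=-\widehat\lambda_at^{|a|}$ and put $\widehat y_u=\widehat\lambda_ut^{|u|}$. We obtain
\[
h_{R,\sigma}(t)=\prod_{u\in\mathcal L}\left(1-(-1)^{\ell(u)}\widehat y_u\right)
=\prod_{u\in\mathcal L}(1-\widehat y_u)^{(-1)^{\ell(u)}}\prod_{\substack{u\in\mathcal L\\\ell(u)\text{ odd}}}(1-\widehat y_u^{\,2}),
\]
which is (\ref{eq: h}), again by (\ref{eq: c}).
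\end{proof}

\end{document}
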